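\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\un}[1]{\underline{#1}}

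\title[Banach principal series in arbitrary characteristic]{On the irreducibility of Banach principal series in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a non-archimedean local field $F$, and let $C$ be a complete non-archimedean field with the same residue characteristic $p$. Either field may have characteristic $p$. We reduce the topological irreducibility of Banach principal series of $G$ over $C$ to the rank one Levi subgroups attached to simple roots. This answers a question of Abe and Herzig for all $F$ and $C$. We solve the rank one problem whenever $F$ has characteristic $0$ or $C$ is discretely valued. If moreover $F$ and $C$ have different characteristics, the criterion of Abe--Herzig for unitary inducing representations holds without unitarity. For split groups we obtain a sharp form of Schneider's conjecture in all characteristics.
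\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $G=\un G(F)$ with $\un G$ connected reductive over $F$. Let $C$ be a field that is complete for a non-trivial non-archimedean absolute value with $|p|<1$. When $F$ and $C$ are finite over $\Q_p$, Abe and Herzig \cite{AH1} determined which unitary Banach principal series of $G$ over $C$ are topologically irreducible. Their method uses the density of locally analytic vectors in closed subrepresentations, which rests on the noetherian theory of \cite{ST}. That theory does not apply when $F=\mathbb F_q(\!(T)\!)$, nor when $C$ is $\mathbb C_p$ or $\mathbb F_p(\!(T)\!)$. We give a method that works for all $F$ and $C$, and that needs neither unitarity nor a condition on $p$.

Let $B=ZU\subset P=LN$ be a minimal and a standard parabolic subgroup, and let $\Delta_L\subset\Delta$ be the simple roots of $L$ and of $G$. Throughout, $\tau$ is a finite-dimensional absolutely irreducible continuous representation of $L$ over $C$. We study the Banach space
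\[
\Ind_P^G\tau:=\{f\colon G\to\tau\text{ continuous}: f(gb)=\tau(b)^{-1}f(g)\text{ for }g\in G,\ b\in P\},
\]
with $G$ acting by left translation. The coinvariants $\sigma:=\tau_{U\cap L}$ form an absolutely irreducible representation of $Z$ (Lemma~\ref{lem:fd}). For $\alpha\in\Delta$ let $L_\alpha$ be the standard Levi subgroup with simple root $\alpha$, let $L'_\alpha$ be the group generated by the root subgroups $U_{\pm\alpha}$, and put
\[
I_\alpha(\sigma):=\Ind_{B\cap L_\alpha}^{L_\alpha}\sigma .
\]

\subsection{A criterion}
The following statement, for $P=B$ and for $F$, $C$ finite over $\Q_p$, was raised as a question in \cite[\S1.2]{AH1}.

\begin{thm}\label{thm:A}
For all $F$ and $C$, the representation $\Ind_P^G\tau$ is irreducible if and only if $I_\alpha(\sigma)$ is irreducible for every $\alpha\in\Delta\setminus\Delta_L$.
\end{thm}

To decide the rank one case we use the following hypothesis. Recall that smooth and locally analytic representations are H\"older continuous.

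\begin{assump}\label{ass}
Either $\operatorname{char}F=0$, or $C$ is discretely valued, or $\sigma$ is H\"older continuous.
\end{assump}

\begin{thm}\label{thm:B}
Under Assumption~\ref{ass}, $\Ind_P^G\tau$ is reducible if and only if for some $\alpha\in\Delta\setminus\Delta_L$ the group $U_\alpha$ acts unipotently on a nonzero subrepresentation of $I_\alpha(\sigma)$. If $\operatorname{char}F=\operatorname{char}C=0$, this condition on $\alpha$ says that $I_\alpha(\sigma)$ has a nonzero finite-dimensional subrepresentation.
\end{thm}

We do not know whether Assumption~\ref{ass} can be removed. By Theorem~\ref{thm:A} this is a question in rank one.

\subsection{The unitary case and the case of distinct characteristics}
Our next result extends \cite[Theorem~1.1]{AH1}.

\begin{thm}\label{thm:C}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\tau$ is unitary, and $F$, $C$ are arbitrary;
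\item[(b)] $\operatorname{char}F=0$ and $\operatorname{char}C=p$;
\item[(c)] $\operatorname{char}F=p$, and $C$ is discretely valued of characteristic $0$.
\end{enumerate}
Then the following are equivalent:
\begin{enumerate}
\item[(i)] $\Ind_P^G\tau$ is reducible;
\item[(ii)] $\tau$ is trivial on $Z\cap L'_\alpha$ for some $\alpha\in\Delta\setminus\Delta_L$;
\item[(iii)] $\tau$ extends from $P$ to a strictly larger parabolic subgroup.
\end{enumerate}
\end{thm}

In particular, case (c) settles the problem for all reductive groups over local function fields, with coefficients in a finite extension of $\Q_p$.

\subsection{Schneider's conjecture}
Call a character $F^\times\to C^\times$ \emph{non-positive algebraic} if it equals $(\kappa_1\cdots\kappa_d)^{-1}$ for some $d\ge0$ and some continuous embeddings $\kappa_i$ of the field $F$ into a finite extension of $C$.

\begin{thm}\label{thm:D}
Let $\un G$ be split and let $\chi\colon Z\to C^\times$ be a continuous character satisfying Assumption~\ref{ass}. Then $\Ind_B^G\chi$ is reducible if and only if $\chi\circ\alpha^\vee$ is non-positive algebraic for some simple root $\alpha$.
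\end{thm}

For $F$ and $C$ finite over $\Q_p$ this implies Schneider's conjecture \cite[Conjecture~2.5]{Sch}, as corrected in \cite[\S1.2]{AH1}. In equal characteristic $p$ the embeddings $\kappa_i$ vary in continuous families, and principal series can have infinite length (Remark~\ref{rk:length}).

\subsection{Sketch of proof of Theorem~\ref{thm:A}}
Let $\pi$ be a nonzero closed subrepresentation. Under the powers of a dominant element of the split torus, a function grows fastest along a union of Bruhat cells determined by $|\sigma|$. Since there is no bounded Haar measure, this asymptotic information forces $\pi$ to contain explicit functions $\Theta_x(h)$, supported near a Schubert variety $X_x$ (Proposition~\ref{prop:start}). We then shrink $X_x$, one simple reflection at a time. Each step removes a root $\beta$ from an inversion set. If $\beta$ is not simple, the step always succeeds. If $\beta$ is simple, it succeeds when $I_\beta(\sigma)$ is irreducible (Proposition~\ref{prop:step}). In the end $\pi$ contains a function supported in the big cell of $G/P$, and such a function generates everything.

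\subsection{Previous work}
For $F$ and $C$ finite over $\Q_p$, and under a restriction on $p$, the paper \cite{AH1} proves Theorem~\ref{thm:C}(a), sufficient conditions for irreducibility in the split case, and many rank one cases. Theorem~\ref{thm:D} for $\GL_2$ and $\GL_3$ over such fields is in \cite{AH2}, and strictly dominant characters were treated in \cite{BH}. Over $\mathbb C_p$, Mihara \cite{Mih} proves a weak form of irreducibility for certain inductions to a compact group of $2\times2$ matrices. Linden \cite{Lin} constructs Orlik--Strauch functors in characteristic $p$.

Lemma~\ref{lem:gen} and Corollary~\ref{cor:bigcell} adapt the big cell argument of \cite{AH1,AH2}, which has a precursor modulo $p$ in \cite{Vig}. Lemma~\ref{lem:haar} is the familiar absence of a $p$-adic Haar measure, also used in \cite{AH1}. Lemma~\ref{lem:mautner} is Mautner's argument, and Lemma~\ref{lem:growth} is an analogue of Langlands' lemma on leading asymptotics.

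\subsection{Notation}
Algebraic groups are underlined, and we drop the underline for $F$-points. Let $\varpi$ be a uniformizer of $F$ and $\cO$ the valuation ring of $C$. Let $\un S$ be the maximal split torus of $\un Z$, let $\Phi$ be the set of non-divisible roots, and let $W$ be the Weyl group. For $M\subset\Delta$ we have $P_M=L_MN_M$ and $W_M$, and a bar denotes the opposite group. Fix a dominant cocharacter $\xi_M$ of $\un S$ with centralizer $\un L_M$. Then $z_M:=\xi_M(\varpi^{-1})$ \emph{contracts} $\ov N_M$, meaning that $z_M^nuz_M^{-n}\to1$ for $u\in\ov N_M$. Fix a special maximal compact subgroup $K$ with $L_M=(K\cap L_M)(B\cap L_M)$ for all $M$.

Let $L'_M$ be generated by $U\cap L_M$ and $\ov U\cap L_M$. By \cite[II.3, II.4]{AHHV} we have $L_M=ZL'_M$, and $Z\cap L'_M$ is generated by the $Z\cap L'_\alpha$ with $\alpha\in M$. So a continuous representation of $Z$ that is trivial on these groups extends continuously to $P_M$, with $L'_MN_M$ acting trivially.

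We write $\cC$, $\cC_0$, $\cC_c$ for continuous functions, for those vanishing at infinity, and for those with compact support. Supports are closed, and irreducible means topologically irreducible. A group acts \emph{unipotently} if a power of its augmentation ideal acts by zero. Fix a matrix embedding of the group under consideration and put $d(g):=|g-1|$. Then $\sigma$ is \emph{H\"older continuous} if $\|\sigma(m)-1\|=O(d(m)^\epsilon)$ near $1$ for some $\epsilon>0$.

\section{Irreducibility criterion}

\subsection{Preliminaries}

\begin{lem}\label{lem:gen}
Let $N'\subset\ov U$ be a closed subgroup that is normalized and contracted by $z\in S$, and let $N_0\subset N'$ be an open subgroup with $zN_0z^{-1}\subset N_0$. Let $E$ be a Banach space. Let $\cK\subset\cC_0(N_0,E)\subset\cC_0(N',E)$ be a closed additive subgroup that is stable under left translation by $N_0$ and under $h\mapsto h(z^{-1}\cdot z)$. Then $1_V\otimes h(n)\in\cK$ for all $h\in\cK$, all $n\in N_0$ and all compact open $V\subset N_0$.
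\end{lem}

\begin{proof}
It suffices to prove this modulo any given open ball of $E$. Then $h$ becomes locally constant with compact support, and its values generate a finite $p$-group $A$. We claim that $h$ generates $\cC_c(N_0,A)$ under the given operations.

Suppose $A\neq0$, and let $N_1\subset N_0$ be a compact open subgroup containing $\supp h$. As $N_1$ is pro-$p$, the finite $p$-group $\Z[N_1]h$ has a nonzero fixed vector $1_{N_1}\otimes a$. The groups $z^nN_1z^{-n}$ form a basis of neighborhoods of $1$, so this vector generates $\cC_c(N_0,\Z a)$. Now pass to $A/\Z a$ and use induction on $|A|$.
\end{proof}

\begin{cor}\label{cor:bigcell}
If a closed subrepresentation $\pi\subset\Ind_P^G\tau$ contains a nonzero function with support in $\ov NP/P$, then $\pi=\Ind_P^G\tau$.
\end{cor}

\begin{proof}
The element $z_{\Delta_L}$ acts on $\tau$ by a scalar. Lemma~\ref{lem:gen}, applied with large compact $N_0$, gives $v\ne0$ with $\cC_c(\ov N,C)\otimes v\subset\pi$. The set of such $v$ is $L$-stable, so $\pi\supset\cC_c(\ov N,\tau)$. The translates of this space span $\Ind_P^G\tau$.
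\end{proof}

\begin{lem}\label{lem:haar}
Let a pro-$p$ group $\Gamma$ act continuously on a locally profinite space $\mathcal X$, and let $\ell$ be a $\Gamma$-invariant bounded linear map from $\cC_0(\mathcal X,E)$ to a Banach space. If all points of an open subset $\mathcal X'$ have infinite orbits, then $\ell$ vanishes on $\cC_0(\mathcal X',E)$.
\end{lem}

\begin{proof}
Let $V\subset\mathcal X'$ be compact open, and shrink $\Gamma$ so that it preserves $V$. Given $r$, compactness shows that all orbits of $\Gamma$ on a sufficiently fine $\Gamma$-stable partition of $V$ have size divisible by $p^r$. Hence $|\ell(1_V\otimes v)|\le|p|^r\|\ell\||v|$ for every $r$.
\end{proof}

\begin{lem}\label{lem:mautner}
Let $E$ be a Banach representation of $L_M$ on which each element of $S$ multiplies all norms by the same constant. Then $L'_M$ acts trivially on every finite-dimensional $S$-stable subspace $E'$.
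\end{lem}

\begin{proof}
For $u$ in a root subgroup, the norm of $(u-1)|_{E'}$ is unchanged when $u$ is conjugated by $S$. Such conjugates come arbitrarily close to $1$, so this norm is $0$.
\end{proof}

\begin{lem}\label{lem:fd}
The groups $U\cap L$ and $\ov U\cap L$ act unipotently on $\tau$, and $\tau_{U\cap L}$ is an absolutely irreducible representation of $Z$.
\end{lem}

\begin{proof}
We may take $L=G$ and pass to any finite extension of $C$ containing the eigenvalues of $z_\varnothing$. Since $z_\varnothing$ contracts $\ov U$, each $\tau(u)-1$ with $u\in\ov U$ strictly decreases the absolute values of generalized eigenvalues. So $\ov U$ acts unipotently, and likewise $U$. Let $\sigma'\subset\tau^{\ov U}$ be an irreducible $Z$-subrepresentation. As $U\ov B$ is dense in $G$, the set $U\sigma'$ spans $\tau$. Hence $\sigma'$ surjects onto $\tau_U\ne0$.
\end{proof}

\subsection{The flag variety}
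Fix a finite-dimensional absolutely irreducible continuous representation $\sigma$ of $Z$. The torus $S$ acts on it by a character $\omega$, and we define $\lambda\in X^*(\un S)\otimes\R$ by $|\omega|=|\lambda|_F$. As $Z/S$ is compact, $|\omega|$ extends to a positive character of $Z$, and $\sigma$ has a norm on which $Z$ acts through this character.

Let $\Delta_1$ be the set of $\alpha\in\Delta$ such that $\sigma$ is trivial on $Z\cap L'_\alpha$. Extend $\sigma$ to $P_1:=P_{\Delta_1}=L_1N_1$, and put
\[
X:=G/P_1,\qquad \cE:=G\times^{P_1}\sigma,\qquad I:=\Ind_{P_1}^G\sigma .
\]
Thus $I$ is the space of continuous sections of the bundle $\cE$ over $X$. The norm of $\sigma$ defines a $K$-invariant norm on $\cE$. An element $g\in G$ maps $\cE_y$ to $\cE_{gy}$ and multiplies norms by a factor $c(g,y)$. This cocycle is locally constant in $y$.

Let $x=wP_1$ be a point of $X^S=W/W_{\Delta_1}$. Then $Z$ acts irreducibly on $\cE_x$, and $S$ acts by $\omega_x:=w\omega$. Put $\lambda_x:=w\lambda$. Let $\Phi_x$ be the set of roots of $w\ov N_1w^{-1}$, and let $U_x$, $\ov U_x$ be the intersections of this group with $U$, $\ov U$. We use the following standard facts on the Bruhat decomposition \cite[\S21]{Bor}.
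\begin{itemize}
\item The map $(\bar u,u)\mapsto\bar uux$ is an open embedding $\ov U_x\times U_x\to X$. We have $Bx=U_xx$ and $X^x:=\ov Bx=\ov U_xx$.
\item The closure $X_x$ of $Bx$ is $\bigcup_{y\le x}By$, and the closure of $X^x$ is $\bigcup_{y\ge x}X^y$. If $X_x$ meets $X^y$, then $y\le x$.
\item For $\alpha\in\Delta$ we have $s_\alpha x<x$ if and only if $\alpha\in\Phi_x$, and then $X_x$ is $P_\alpha$-stable. The point $x$ is the least element of $W_Mx$ if and only if $\Phi_x\cap M=\varnothing$, and then $B\cap L_M$ fixes $x$.
\item If $\gamma\notin\Phi_x$, then $U_\gamma$ fixes $x$ and acts trivially on $\cE_x$.
\end{itemize}
We identify a section $f$ over $X^x$ with the function $\bar u\mapsto\bar u^{-1}f(\bar ux)$ from $\ov U_x$ to $\cE_x$.

If $\alpha\in\Delta$ and $\bar u=kmu$ is an Iwasawa decomposition of $\bar u\in U_{-\alpha}$ in $L_\alpha$, then $|\alpha|_F(m)\ge1$. Hence
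\begin{equation}\label{eq:rankone}
c(\,\cdot\,,x)\text{ is bounded on }U_{-\alpha}\quad\text{if $-\alpha\in\Phi_x$ and $\langle\lambda_x,\alpha^\vee\rangle\le0$.}
\end{equation}

\subsection{Growth under the torus}\label{sec:growth}
Let $M\subset\Delta$ and $x\in X^S$. Put
\[
z:=z_M,\qquad \tilde z:=\omega_x(z)^{-1}z,\qquad Y_0:=L_Mx,\qquad Y:=\ov N_MY_0=\bigcup_{y\in W_Mx}X^y .
\]
The set $Y_0$ is compact, and $\tilde z$ acts trivially on $\cE|_{Y_0}$. For $e=ue_0$ with $u\in\ov N_M$ and $e_0\in\cE|_{Y_0}$ we put
\[
|e|_Y:=\lim_{n\to\infty}|\tilde z^ne|=|e_0|.
\]
Let $\cC_0(Y)$ be the Banach space of continuous sections over $Y$ that vanish at infinity for this norm. The group $\ov P_M$ acts on it by bounded operators, and $\ov N_M$ and $\tilde z$ act isometrically.

If $\langle\lambda_x,\alpha^\vee\rangle=0$ for all $\alpha\in M$, then $|\omega_x|$ extends to a positive character of $L_M$. By the Iwasawa decomposition, $L_M$ then multiplies $|\cdot|_Y$ by this character. In particular $|\cdot|_Y$ is $\ov U$-invariant in this case.

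Now let $A\subset X$ be a closed $P_M$-stable subset containing $x$, and assume that
\begin{equation}\label{eq:star}
\lambda_x-\lambda_y\in\R_{\ge0}\Delta\setminus\R M\qquad\text{for all }y\in A^S\setminus W_Mx .
\end{equation}
Thus $|\omega_y(z)|<|\omega_x(z)|$ for these $y$. The set $\Omega:=\ov N_MA$ is open and $\ov P_M$-stable. Let $I(\Omega)\subset I$ consist of the sections with support in $\Omega$.

\begin{lem}\label{lem:growth}
There is a constant $c_0$ such that every $f\in I(\Omega)$ satisfies $f|_Y\in\cC_0(Y)$ and $\limsup_n\|\tilde z^nf\|\le c_0\|f\|_Y$.
\end{lem}

\begin{proof}
Put $q_n(y):=|\omega_x(z)|^{-n}c(z^n,y)$. Then $q_{n+m}(y)=q_n(y)q_m(z^ny)$ and $\|\tilde z^nf\|=\sup_yq_n(y)|f(y)|$. Let $\ov N_0\subset\ov N_M$ be a compact open subgroup with $z\ov N_0z^{-1}\subset\ov N_0$. Then $D:=\ov N_0A$ is compact open, $zD\subset D$, and $\Omega=\bigcup_nz^{-n}D$.

For $y\in\Omega$ the sequence $z^ny$ converges to a point of $L_MA^S$, and this point lies in $Y_0$ exactly when $y\in Y$. By \eqref{eq:star}, the locally constant function $q_1$ equals $1$ on $Y_0$ and is less than $1$ at all other fixed points of $z$ in $\Omega$. Hence $q_\infty:=\lim q_n$ exists on $\Omega$. It vanishes off $Y$, and $q_\infty|f|=|f|_Y$ on $Y$.

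The compact set $D':=\{y\in D:q_1(y)>1\}$ contains no fixed point of $z$. We claim that the number of visits of a $z$-orbit to $D'$ is bounded. Embed $X$ equivariantly in a projective space $\mathbb P(\bigoplus_iV_i)$, where $z$ acts on $V_i$ by $\varpi^i$. On $D'$ the ratio of the two largest among the norms $|v_i|$ is bounded. Along an orbit, each ratio $|v_i|/|v_j|$ with $i\ne j$ lies in a given compact subset of $\R_{>0}$ a bounded number of times. This proves the claim. So there is $c_0\ge1$ with $q_n\le c_0$ on $D$ for all $n$.

Let $y\in\Omega$ and $r>q_\infty(y)|f(y)|$. For some $n$ we have $z^ny\in D$ and $q_n(y)|f(y)|<r$. Both conditions hold on a neighborhood of $y$, and there $q_m|f|\le c_0r$ for $n\le m\le\infty$. As $\supp f$ is compact, both assertions follow.
\end{proof}

\subsection{Functions supported near Schubert varieties}
Call $x\in X^S$ \emph{positive} if $\langle\lambda_x,\gamma^\vee\rangle>0$ for all $\gamma\in\Phi_x\cap\Phi^+$.

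\begin{lem}\label{lem:positive}
Let $x$ be positive.
\begin{enumerate}
\item[(i)] If $y\le x$, then $\lambda_x-\lambda_y\in\R_{\ge0}\Delta$. If this difference lies in $\R M$, then $y\in W_Mx$.
\item[(ii)] If $\alpha\in\Delta\cap\Phi_x$, then $s_\alpha x$ is positive.
\end{enumerate}
\end{lem}

\begin{proof}
Part (ii) holds because $\Phi_{s_\alpha x}\cap\Phi^+\subset s_\alpha(\Phi_x\cap\Phi^+)$.

For (i), let $v\le w$ be the shortest representatives of $y$ and $x$. Positivity says that $\langle\lambda,\beta^\vee\rangle<0$ whenever $\beta>0$ and $w\beta<0$. For any $\lambda$ and $v\le w$ with this property we show that $w\lambda-v\lambda\in\R_{\ge0}\Delta$, and that it lies in $\R M$ only if $v\in W_Mw$. We use induction on $\ell(w)$.

Write $w=w's_\delta>w'$ with $\delta$ simple. Put $\lambda':=s_\delta\lambda$ and $v':=\min(v,vs_\delta)\le w'$. The inductive hypothesis applies to $(\lambda',v',w')$. If $v=v's_\delta$, then $w\lambda-v\lambda=w'\lambda'-v'\lambda'$ and we are done. If $v=v'$, then $v\delta>0$ and
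\[
w\lambda-v\lambda=(w'\lambda'-v\lambda')-\langle\lambda,\delta^\vee\rangle v\delta\in\R_{\ge0}\Delta .
\]
If this lies in $\R M$, so do both terms. Then $vs_\delta\in W_Mw$ and $v=s_{v\delta}vs_\delta\in W_Mw$.
\end{proof}

For positive $x$ and $h\in\cC_c(\ov U_x,\cE_x)$, define a section $\Theta_x(h)$ by
\[
\Theta_x(h)(\bar uux):=\bar uu\cdot h(\bar u)\qquad(\bar u\in\ov U_x,\ u\in U_x),
\]
extended by zero to $X$.

\begin{lem}
We have $\Theta_x(h)\in I$, and its support lies in $\ov U_xX_x$.
\end{lem}

\begin{proof}
It suffices to show that $c(u,x)\to0$ as $u\to\infty$ in $U_x$. Take $M=\varnothing$ and $A=X_x$ in \S\ref{sec:growth}, so that $Y=X^x$. Condition \eqref{eq:star} holds by Lemma~\ref{lem:positive}. Every large $u$ is of the form $z^nu_0z^{-n}$, with $n$ large and $u_0$ in a fixed compact subset of $U_x\setminus\{1\}$. Then $c(u,x)=q_n(u_0x)c(u_0,x)$. This tends to $0$ uniformly in $u_0$: apply Lemma~\ref{lem:growth} to a section that vanishes on $X^x$ and is nonzero at all the points $u_0x$.
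\end{proof}

The map $\Theta_x$ commutes with $\ov U_x$ and with $S$. We say that a closed subrepresentation $\pi\subset I$ \emph{reaches} $x$ if $x$ is positive and $\Theta_x(h)\in\pi$ for some $h\neq0$.

\begin{lem}\label{lem:lift}
In the setting of Lemma~\ref{lem:growth}, suppose that $x$ is positive and is the least element of $W_Mx$. Let $\pi\subset I$ be a closed subrepresentation. If the closure of $(\pi\cap I(\Omega))|_Y$ in $\cC_0(Y)$ contains $\cC_c(\ov U_x,\cE_x)$, then $\pi$ reaches $x$.
\end{lem}

\begin{proof}
Write $\ov U_x=N'\rtimes(\ov U_x\cap L_M)$ with $N'\subset\ov N_M$. Let $N_0\subset N'\cap K$ be an open subgroup with $zN_0z^{-1}\subset N_0$. Let $h:=1_{N_0}\otimes h_0$, where $0\ne h_0\in\cC_c(\ov U_x\cap L_M,\cE_x)$. For every $n\ge0$ we have
\[
\Theta_x(h)=\sum_{u\in N_0/z^nN_0z^{-n}}u\,\tilde z^n\Theta_x(h).
\]
By the ultrametric inequality, $\dist(\Theta_x(h),\pi)\le\|\tilde z^n(\Theta_x(h)-f)\|$ for all $f\in\pi$. So Lemma~\ref{lem:growth} gives
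\[
\dist(\Theta_x(h),\pi)\le c_0\|\Theta_x(h)-f\|_Y\qquad\text{for all }f\in\pi\cap I(\Omega).
\]
Since $X_x$ does not meet $X^y$ for $y>x$, the restriction of $\Theta_x(h)$ to $Y$ is $h$ extended by zero. By hypothesis the right-hand side can therefore be made arbitrarily small.
\end{proof}

\subsection{Two adjacent cells}\label{sec:adjacent}
Let $x\in X^S$ and $\alpha\in\Delta\cap\Phi_x$. Put $s:=s_\alpha$ and $x':=sx$, so that $L_\alpha x=\{x\}\sqcup U_{-\alpha}x'$. Let $w$ be the \emph{longest} representative of $x$, and put
\[
\beta:=-w^{-1}\alpha .
\]
This is a root of $N_1$. Since $sw\beta=\alpha$, conjugation by $sw$ identifies $I_\beta(\sigma)$ with the space of continuous sections over $L_\alpha x$.

The roots of $\ov U_x$ form the set $R:=\{\gamma<0:w^{-1}\gamma<0\}$, and $\ov U_x\subset\ov N_\alpha$. We have $\ov U_{x'}=N'\rtimes U_{-\alpha}$, where $N':=s\ov U_xs^{-1}$.

\begin{lem}\label{lem:roots}
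If $\beta$ is simple, then $N'=\ov U_x$. Otherwise there is a root $\gamma\in R$ with $\gamma\notin\Phi_{x'}$.
\end{lem}

\begin{proof}
We have $w^{-1}s=s_\beta w^{-1}$ and $-\alpha\notin R$. If $\beta$ is simple, it follows that $sR=R$. Otherwise there are positive roots $\delta,\delta'\ne\beta$ with $\delta'=-s_\beta\delta$. The roots $w\delta$ and $w\delta'=-sw\delta$ have opposite signs, say $w\delta>0$. Then $\gamma:=-w\delta$ lies in $R$, whereas $w^{-1}s\gamma=\delta'>0$. So $\gamma\notin sR\cup\{-\alpha\}=\Phi_{x'}\cap\Phi^-$.
\end{proof}

\begin{lem}\label{lem:split}
Let $Y=\ov P_Mx$ with $\alpha\in M$, and suppose that $M=\{\alpha\}$ or that $\lambda_x$ is orthogonal to $M$. Let $\cK\ne0$ be a closed $\ov B$-stable subspace of $\cC_0(Y)$. Suppose that restriction to $X^x$ maps $\cK$ injectively into $\cC_0(\ov U_x,\cE_x)$. Then $\beta$ is simple, and $\cK|_{L_\alpha x}$ is nonzero and finite-dimensional.
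\end{lem}

\begin{proof}
The group $\ov U_x$ and the operators $\tilde t:=\omega_x(t)^{-1}t$, for $t\in\xi_\alpha(F^\times)$, act isometrically on $\cK$. The values at $x$ of elements of $\cK$ form a nonzero $Z$-stable subspace, so they fill up $\cE_x$. By Lemma~\ref{lem:gen}, the closure of the image of the unit ball of $\cK$ contains a ball in $\cC_0(\ov U_x,\cE_x)$. By successive approximation, restriction is then an isomorphism of Banach spaces. So evaluation at $x'$ defines a bounded map
\[
\ell\colon\cC_0(\ov U_x,\cE_x)\cong\cK\to\cE_{x'} .
\]
We have $\ell\ne0$. Otherwise $\cK$ would vanish on $X^{x'}$, whose closure contains $X^x$.

If $\beta$ is not simple, take $\gamma$ as in Lemma~\ref{lem:roots}. Then $\ell$ is invariant under $U_\gamma\subset\ov U_x$, which contradicts Lemma~\ref{lem:haar}.

Next, $\ell$ is invariant under the operators $\tilde t$. The group $\xi_\alpha(1+\varpi\cO_F)$ acts by conjugation on $\ov U_x\setminus\{1\}$ with infinite orbits. By Lemma~\ref{lem:haar}, any $f\in\cK$ with $f(x)=0$ has $f(x')=0$. Applying this to the $U_{-\alpha}$-translates of $f$, we see that $f$ vanishes on $L_\alpha x$. Thus $\cK|_{L_\alpha x}\cong\cE_x$.
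\end{proof}

\begin{prop}\label{prop:step}
Suppose that $\beta$ is not simple, or that $I_\beta(\sigma)$ is irreducible. If a closed subrepresentation $\pi\subset I$ reaches $x$, then it reaches $x'$.
\end{prop}

\begin{proof}
Take $M=\{\alpha\}$ and $A=X_x$, so that $Y=X^x\sqcup X^{x'}$. By Lemma~\ref{lem:positive}, the point $x'$ is positive and $|\omega_y(z)|<|\omega_x(z)|=|\omega_{x'}(z)|$ for all other $y\in A^S\setminus\{x\}$. This inequality is the only consequence of \eqref{eq:star} used in Lemmas~\ref{lem:growth} and~\ref{lem:lift}, so these lemmas apply at $x'$. Let $\cK$ be the closure of $(\pi\cap I(\Omega))|_Y$. It is $\ov P_\alpha$-stable, and it is nonzero because $\pi$ reaches $x$. It suffices to show that $\cK\supset\cC_c(\ov U_{x'},\cE_{x'})$.

The action map $N'\times(Y_0\setminus\{x\})\to X^{x'}$ is a homeomorphism. Hence the sections in $\cC_0(Y)$ that vanish on $X^x$ form the space $\cC_0(N',E)$, where $E$ consists of the sections over $Y_0$ that vanish at $x$. Here $N'$ and $\tilde z$ act as in Lemma~\ref{lem:gen}.

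\emph{Case 1: $\beta$ is simple.} Then $s$ normalizes $N'$. Using also the $s$-translate of the above chart, we get $Y\cong N'\times Y_0$ and $\cC_0(Y)\cong\cC_0(N',I_\beta(\sigma))$. The nonzero subrepresentation $\cK|_{Y_0}$ is dense in $I_\beta(\sigma)$. So $\cK=\cC_0(Y)$ by Lemma~\ref{lem:gen}.

\emph{Case 2: $\beta$ is not simple.} By Lemma~\ref{lem:split} we have $\cK\cap\cC_0(N',E)\neq0$. Translating by $\ov U$ and applying Lemma~\ref{lem:gen}, we find $e\in E$ with $e(x')\ne0$ and $1_{N_0}\otimes e\in\cK$ for all compact open subgroups $N_0\subset N'$.

Take $\gamma$ as in Lemma~\ref{lem:roots}, and $1\ne n\in U_\gamma$. Then $n^{-1}x\notin Y_0$, so $n^{-1}x\notin N_0Y_0$ for small $N_0$. The section $n(1_{N_0}\otimes e)$ lies in $\cK\cap\cC_0(N',E)$. Its restriction $e'$ to $Y_0$ vanishes on a neighborhood of $x$, and $e'(x')=e(x')\ne0$. By Lemma~\ref{lem:gen} again, $\cK$ contains $1_{N_0}\otimes e'$, which is a nonzero element of $\cC_c(\ov U_{x'},\cE_{x'})$.

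Since $\langle\lambda_{x'},\alpha^\vee\rangle<0$, \eqref{eq:rankone} shows that $\cC_0(\ov U_{x'},\cE_{x'})$ embeds continuously in $\cC_0(Y)$. Its intersection with $\cK$ is nonzero, closed and $\ov U_{x'}Z$-stable. By Lemma~\ref{lem:gen} for $z_\varnothing$, and the irreducibility of $\cE_{x'}$, this intersection is the whole space.
\end{proof}

\subsection{The starting point}
Let $\lambda^+$ be the dominant conjugate of $\lambda$, and let $M$ be the set of simple roots orthogonal to it. The points $x$ with $\lambda_x=\lambda^+$ form one $W_M$-orbit. Let $x_0$ be its least element.

\begin{prop}\label{prop:start}
Every nonzero closed subrepresentation $\pi\subset I$ reaches $x_0$.
\end{prop}

\begin{proof}
The point $x_0$ is positive, since $\Phi_{x_0}$ contains no positive root of $L_M$. Condition \eqref{eq:star} holds with $A=X$. Indeed $\lambda^+-\lambda_y\in\R_{\ge0}\Delta$ for all $y$. If this difference lies in $\R M$, it is orthogonal to $\lambda^+$, and then it vanishes because $\lambda^+$ and $\lambda_y$ have the same length.

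Let $\cK\ne0$ be the closure of $\pi|_Y$ in $\cC_0(Y)$. For a downward closed subset $T\subset W_Mx_0$, let $\cK_T$ consist of the elements of $\cK$ that vanish outside the open subset $\bigcup_{y\in T}X^y$ of $Y$. Choose $T$ minimal with $\cK_T\ne0$, and let $x$ be maximal in $T$. Then $X^x$ is closed in that open subset, and restriction maps $\cK_T$ injectively into $\cC_0(\ov U_x,\cE_x)$.

Suppose that $x\ne x_0$, and choose $\alpha\in M\cap\Phi_x$. By Lemmas~\ref{lem:split} and~\ref{lem:mautner}, the root $\beta$ is simple and $I_\beta(\sigma)$ has a nonzero $L'_\beta$-fixed vector. Then the normal subgroup $Z\cap L'_\beta$ of $Z$ has a nonzero fixed vector in $\sigma$, so $\beta\in\Delta_1$. This is impossible, as $\beta$ is a root of $N_1$.

Hence $T=\{x_0\}$. By Lemma~\ref{lem:gen} we get $\cK_T=\cC_0(\ov U_{x_0},\cE_{x_0})$, and we conclude by Lemma~\ref{lem:lift}.
\end{proof}

For $M\subset\Delta$ let $\Sigma_M$ be the space of $\ov U\cap L_M$-invariants in $\Ind_{B\cap L_M}^{L_M}\sigma$. Evaluation at $1$ embeds it $Z$-equivariantly in $\sigma$. So a subrepresentation that meets $\Sigma_M$ non-trivially contains it.

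\begin{cor}\label{cor:rankone}
Let $\alpha\in\Delta$.
\begin{enumerate}
\item[(i)] If $\langle\lambda,\alpha^\vee\rangle\ge0$, then $I_\alpha(\sigma)$ is reducible if and only if $\alpha\in\Delta_1$.
\item[(ii)] If $\langle\lambda,\alpha^\vee\rangle<0$, then $\Sigma_\alpha\cong\sigma$, and every nonzero closed subrepresentation of $I_\alpha(\sigma)$ contains $\Sigma_\alpha$.
\end{enumerate}
\end{cor}

\begin{proof}
We may take $G=L_\alpha$. If $\alpha\in\Delta_1$, then $\langle\lambda,\alpha^\vee\rangle=0$ and $\Sigma_\alpha\cong\sigma$ is a proper subrepresentation. Otherwise $P_1=B$, and we apply Proposition~\ref{prop:start}. In case (i), $x_0$ is the base point and we conclude by Corollary~\ref{cor:bigcell}. In case (ii), $x_0=s_\alpha B$ and $\Theta_{x_0}(h)$ is $U$-invariant, so its $s_\alpha$-translate lies in $\Sigma_\alpha$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
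Let $\sigma=\tau_{U\cap L}$. Frobenius reciprocity gives closed embeddings $\tau\subset\Ind_{B\cap L}^L\sigma$ and $\Ind_P^G\tau\subset\Ind_B^G\sigma$.

Suppose that $I_\alpha(\sigma)$ is irreducible for all $\alpha\notin\Delta_L$. Then $\Delta_1\subset\Delta_L$. For $\alpha\in\Delta_1$, the image of $\tau$ in $I_\alpha(\sigma)$ is fixed by $L'_\alpha$, by Lemma~\ref{lem:mautner}. So the functions in $\Ind_P^G\tau$ are right $L'_\alpha$-invariant, and $\Ind_P^G\tau\subset I$.

Let $\pi\ne0$ be a closed subrepresentation of $\Ind_P^G\tau$. By Proposition~\ref{prop:start} there is a minimal point $x$ reached by $\pi$. Let $w$ be its longest representative, and let $\alpha\in\Delta$ satisfy $w^{-1}\alpha<0$. If $\alpha\notin\Phi_x$, then $w^{-1}\alpha$ is a root of $L_1$. If $\alpha\in\Phi_x$, then $-w^{-1}\alpha\in\Delta_L$, by Proposition~\ref{prop:step} and the minimality of $x$. In either case $w^{-1}\alpha$ is a root of $L$. Hence $w\xi_{\Delta_L}$ is dominant, which forces $w\in W_{\Delta_L}$. So $\pi$ contains a nonzero function $\Theta_x(h)$ supported in $\ov NP$, and $\pi=\Ind_P^G\tau$ by Corollary~\ref{cor:bigcell}.

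Conversely, suppose that $I_\alpha(\sigma)$ is reducible for some $\alpha\notin\Delta_L$. By transitivity of induction we may assume $\Delta=\Delta_L\cup\{\alpha\}$. For $\delta\in\Delta_L$ the representation $I_\delta(\sigma)$ is reducible as well, since it contains the image of $\tau$. By Corollary~\ref{cor:rankone} we get $\langle\lambda,\delta^\vee\rangle<0$ for all $\delta\in\Delta\setminus\Delta_1$. Hence the largest point $x$ of $X^S$ is positive, and the sections $\Theta_x(h)$ are $U$-invariant. Therefore $\Sigma_\Delta\ne0$.

By Corollary~\ref{cor:rankone}, $\Sigma_\alpha$ lies in a proper closed subrepresentation $\tau_\alpha$ of $I_\alpha(\sigma)$. By Lemma~\ref{lem:fd}, $\Sigma_{\Delta_L}\subset\tau$. Now view $f\in\Sigma_\Delta$ as a function on $G$ with values in $\Ind_{B\cap L_M}^{L_M}\sigma$. It is constant on $\ov N_M$, with value in $\Sigma_M$, and $\ov N_MP_M$ is dense in $G$. Taking $M=\Delta_L$ and $M=\{\alpha\}$ gives
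\[
0\ne\Sigma_\Delta\subset\Ind_P^G\tau\cap\Ind_{P_\alpha}^G\tau_\alpha .
\]
On the other hand $L_\alpha/(B\cap L_\alpha)$ is a closed subset of $G/P$, so restriction maps $\Ind_P^G\tau$ onto $I_\alpha(\sigma)$. The intersection is therefore a proper subrepresentation of $\Ind_P^G\tau$. \qed

\section{Applications}

\subsection{Groups of semisimple rank one}\label{sec:rank1}
In \S\S\ref{sec:rank1}--\ref{sec:wild} we assume $\Delta=\{\alpha\}$ and $\langle\lambda,\alpha^\vee\rangle<0$. Let $\pi\subset I=I_\alpha(\sigma)$ be the closed subrepresentation generated by $\Sigma_\alpha$. By Corollary~\ref{cor:rankone}, $I$ is irreducible if and only if $\pi=I$. Since $U\ov B$ is dense in $G$, the space $\pi$ is the closed span of $U\Sigma_\alpha$.

Let $\un H$ be the isotropic almost simple factor of the simply-connected cover of $\un G^{\der}$, and let $\un Z_H$ be the preimage of $\un Z$ in it. Then $X$ is also the flag variety of $H$. For $g\in\ov UZ_HU$ let $m(g)\in Z_H$ be the middle factor. The space $\Sigma_\alpha$ consists of the functions
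\[
f_v(g)=\sigma(m(g))^{-1}v\qquad(v\in\sigma).
\]
Let $s\in H$ represent $s_\alpha$. Let $t$ be an element of the maximal split torus of $Z_H$ that contracts $\ov U$. Then $tf_v=\omega(t)f_v$ and $|\omega(t)|<1$.

\begin{prop}\label{prop:holder}
If $\sigma|_{Z_H}$ is H\"older continuous and $\pi\ne I$, then $U$ acts unipotently on $\pi$.
\end{prop}

\begin{proof}
Let $\epsilon$ be a H\"older exponent and fix $k\ge1$. We claim that
\begin{equation}\label{eq:diff}
\bigl((g_1-1)\cdots(g_k-1)f_v\bigr)(g)=O(\delta^{k\epsilon})\qquad\text{if $g_i\in H$ and $d(g_i)\le\delta\to0$,}
\end{equation}
uniformly for $g$ in a compact subset of $\ov UZ_HU$. We use the factorization of Host--Kra cubes, cf.\ \cite[Appendix~E]{GT}.

For $T\subset\{1,\dots,k\}$ let $g_T$ be the ordered product of the $g_i$ with $i\in T$. Put $m_T:=m(g_T^{-1}g)^{-1}m(g)$, so that $(g_Tf_v)(g)=\sigma(m_T)f_v(g)$. Order the subsets totally, refining inclusion, and define $n_T\in Z_H$ recursively by the ordered product $m_T=\prod_{T'\subset T}n_{T'}$. Then $n_\varnothing=1$, and $n_T$ is an analytic function of $g$ and the $g_i$. By induction on $T$, it equals $1$ as soon as $g_i=1$ for one $i\in T$. Hence $d(n_T)=O(\delta^{|T|})$, and $a_T:=\sigma(n_T)-1$ is $O(\delta^{|T|\epsilon})$. In the expansion of $\sum_T(-1)^{|T|}\prod_{T'\subset T}(1+a_{T'})$, only the products $a_{T_1}\cdots a_{T_r}$ with $\bigcup_jT_j=\{1,\dots,k\}$ survive. This proves \eqref{eq:diff}.

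Let $f:=(u_1-1)\cdots(u_k-1)f_v$ with $u_i\in U$. For $u_0$ in a compact subset of $U\setminus\{1\}$ we have $u_0s\in\ov UZ_HU$, and \eqref{eq:diff} gives
\begin{align*}
f(t^nu_0t^{-n}s)&=\omega(t)^{-2n}\Bigl(\prod_i(t^{-n}u_it^n-1)f_v\Bigr)(u_0s)\\
&=O\bigl(|\omega(t)|^{-2n}|\alpha(t)|_F^{-nk\epsilon}\bigr).
\end{align*}
Choose $k$, independently of $v$ and the $u_i$, so that this tends to $0$. Then $s^{-1}f$ lies in $\cC_0(\ov U,\sigma)$, which embeds continuously in $I$ by \eqref{eq:rankone}. If $f\ne0$, then Lemma~\ref{lem:gen} and Corollary~\ref{cor:bigcell} give $\pi=I$. So the $k$-th power of the augmentation ideal of $U$ kills $\Sigma_\alpha$, and hence kills $\pi$.
\end{proof}

If $\operatorname{char}F=0$, every $\sigma$ is H\"older continuous. Indeed $\|\sigma(m^p)-1\|\le r\|\sigma(m)-1\|$ near $1$ for some $r<1$, and every $m$ near $1$ has a $p$-th root $m'$ with $d(m')=|p|_F^{-1}d(m)$. If $\operatorname{char}F=p$, then $1+\varpi\cO_F$ is an infinite product of copies of $\Z_p$, and the modulus of continuity of a character can decay arbitrarily slowly.

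\subsection{Representations that are not H\"older continuous}\label{sec:wild}

\begin{lem}\label{lem:scalar}
The representation $\sigma$ is always H\"older continuous on $Z_H^{\der}:=\un Z_H^{\der}(F)$, say with exponent $\epsilon$. For $m\in Z_H$ near $1$, the operator $\sigma(m)$ lies within $O(d(m)^\epsilon)$ of a scalar.
\end{lem}

\begin{proof}
The group $\un Z_H^{\der}$ is simply connected. So its Lie algebra is spanned over $\ov F$ by root vectors and coroots, and has no nonzero coinvariants for the adjoint action. Neighborhoods of $1$ are Zariski dense. Hence there are $m_1,\dots,m_r\in Z_H^{\der}$ with $\|\sigma(m_i)-1\|\le\frac12$ such that the images of the $\Ad(m_i)-1$ span the Lie algebra. Then $(g_i)\mapsto\prod_i[m_i,g_i]$ is a submersion at the identity. So every $m\in Z_H^{\der}$ near $1$ is such a product with $d(g_i)=O(d(m))$, and
\[
\|\sigma(m)-1\|\le\tfrac12\max_i\|\sigma(g_i)-1\| .
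\]
Iterating gives the first claim.

For $m\in Z_H$ and fixed $m'\in Z$, the commutator $[m,m']$ comes from an element of $Z_H^{\der}$ at distance $O(d(m))$ from $1$. Finitely many $\sigma(m')$ span $\End(\sigma)$. Thus $\sigma(m)$ commutes with a basis of $\End(\sigma)$ up to $O(d(m)^\epsilon)$, which gives the second claim.
\end{proof}

Let $\fh$ and $\fd$ be the Lie algebras of $\un H$ and of the torus $\un D:=\un Z_H/\un Z_H^{\der}$. For $\zeta\in\fh$ and $g\in\ov UZ_HU$, let $P_\zeta(gB)\in\fd$ be the derivative at $h=1$, in the direction $\zeta$, of the image of $m(hg)m(g)^{-1}$ in $D$. Let $H_0=\ov U_0Z_0U_0$ be a small compact open subgroup of $H$ with an Iwahori decomposition and with $t\ov U_0t^{-1}\subset\ov U_0$. Put $V:=H_0B/B\cong\ov U_0$.

\begin{lem}\label{lem:dense}
The $H_0$-translates of the functions $P_\zeta$ span a dense $F$-subspace of $\cC(V,\fd)$.
\end{lem}

\begin{proof}
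Let $\mu$ be a continuous functional that kills these translates. By the Hahn--Banach theorem it suffices to show $\mu=0$. Extend scalars to a finite extension $F'$ that splits $\un H$, and choose a Borel subgroup inside $\un Z_H\un U$ with maximal torus in $\un Z_H$. Let $\gamma_1,\dots,\gamma_r$ be the absolute simple roots outside $\un Z_H$. Their fundamental weights identify $\un D$ with $\mathbb G_m^r$, so $\mu$ becomes a tuple of measures $\mu_i$ on $V$.

The $i$-th coordinate of $m(g)$ is the highest weight matrix coefficient $\Delta_i(g)$ of the $i$-th fundamental representation. Fix $i$, and let $u(a)$ parametrize the root group of $\gamma_i$. Then $\Delta_j(u(a)g)=\Delta_j(g)$ for $j\ne i$, and
\[
\Delta_i(u(a)g)=\Delta_i(g)(1+aQ(g))
\]
for a non-constant rational function $Q$ on the flag variety. In particular $Q(u(a)g)=Q(g)/(1+aQ(g))$. Taking $\zeta$ tangent to $u(a)$, we get
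\[
\int_VQ(hy)\,d\mu_i(y)=0\qquad\text{for }h\in H_0 .
\]
Near $h=1$ the left side is a convergent power series in local coordinates. So it vanishes for all $h\in\un H(F'')$ near $1$, for any complete extension $F''/F'$. Replacing $h$ by $u(a)h$ and expanding in $a$ gives $\int_VQ(hy)^n\,d\mu_i(y)=0$ for all $n\ge1$.

Choose $F''$ and $h$ near $1$ such that $h$ is a generic point of $\un H$ over $F'$, for example by using a Gauss norm. Two distinct points of $X$ are opposite, so their orbit is Zariski dense in the square of the flag variety. Hence $y\mapsto Q(hy)$ is injective on $V$, and it has no zero there. By Kaplansky's theorem \cite{Kap}, a unital subalgebra of $\cC(V,F'')$ that separates points is dense. So the positive powers of this function span a dense subspace, and $\mu_i=0$.
\end{proof}

\begin{prop}\label{prop:wild}
If $C$ is discretely valued and $\sigma|_{Z_H}$ is not H\"older continuous, then $\pi=I$.
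\end{prop}

\begin{proof}
Let $\varpi_C$ be a uniformizer of $C$. We compute operator norms with respect to a lattice $\sigma^0\subset\sigma$, and we take $H_0$ so small that $\|\sigma(m)-1\|<1$ on $Z_0$. We will show that restriction $\pi\to\cC(\ov U_0,\sigma)$ is surjective. Then $\pi$ contains a nonzero section that vanishes on a non-empty open set. A translate of it is supported in the big cell, so Corollary~\ref{cor:bigcell} applies.

\emph{Step 1: choice of scales.} Choose a lattice $\fd_0\subset\fd$ and an analytic map $\iota\colon\fd_0\to Z_0$ with $\iota(0)=1$, whose projection to $D$ has the identity as its derivative at $0$. Every $m\in Z_H$ near $1$ is $m'\iota(a)$ with $m'\in Z_H^{\der}$, where $d(m')$ and $|a|$ are $O(d(m))$. By Lemma~\ref{lem:scalar},
\begin{equation}\label{eq:iota}
\sigma(m)=\sigma(\iota(a))+O(d(m)^\epsilon).
\end{equation}
Choose an integer $b\ge1$ with $d(tgt^{-1})\le|\varpi|_F^{-b}d(g)$. Choose $\theta<1$ with $\theta>|\varpi|_F^\epsilon$ and $\theta^b\ge|\omega(t)|^2$. Put
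\[
\eta_n:=\max_{a\in\varpi^n\fd_0}\|\sigma(\iota(a))-1\|\quad(n\ge0),\qquad
\tilde\eta_n:=\max(\eta_n,\theta\tilde\eta_{n-1}),\quad\tilde\eta_{-1}:=1 .
\]
Both sequences are non-increasing, and $\tilde\eta_n\ge\theta^{n+1}$. By \eqref{eq:iota} we have $\|\sigma(m)-1\|=O(\tilde\eta_n)$ for $m\in Z_0$ with $d(m)=O(|\varpi|_F^n)$.

We claim that for every $j\ge1$ there are arbitrarily large $n$ with
\begin{equation}\label{eq:scale}
\tilde\eta_n=\eta_n=\eta_{n+j}>\eta_{n+j+1}.
\end{equation}
If one of the two equalities fails at $n$, then $\tilde\eta_{n+j}\le\max(\theta,|\varpi_C|)\tilde\eta_{n-1}$. If this happened for all large $n$, then $\eta_n$ would decay exponentially, and $\sigma|_{Z_H}$ would be H\"older continuous by \eqref{eq:iota}. So the equalities hold for arbitrarily large $n$. They pass from $n$ to $n+1$ as long as the inequality fails. Since $\eta_n\to0$, the claim follows.

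\emph{Step 2: an additive map.} Fix $j$, and let $n$ satisfy \eqref{eq:scale} and be large in terms of $j$. Choose $c_n\in C$ with $|c_n|=\eta_n$, and put
\[
\phi(a):=c_n^{-1}\bigl(\sigma(\iota(\varpi^na))-1\bigr)\bmod\varpi_C\qquad(a\in\fd_0).
\]
Errors of size $O(|\varpi|_F^{n\epsilon})$ are negligible here, since $\eta_n\ge\theta^{n+1}$. So $\phi(a)$ is a scalar, by Lemma~\ref{lem:scalar}. Modulo $Z_H^{\der}$ we have $\iota(\varpi^na)\iota(\varpi^na')=\iota(\varpi^n(a+a'))\iota(e)$ with $e=O(|\varpi|_F^{2n})$. Together with \eqref{eq:scale} and $\eta_n<1$, this shows that $\phi$ is additive. It vanishes on $\varpi^{j+1}\fd_0$ but not on $\varpi^j\fd_0$.

\emph{Step 3: bounded elements of $\pi$.} Fix a lattice $\fh_0\subset\fh$ with $P_\zeta(V)\subset\fd_0$ for $\zeta\in\fh_0$. Fix also an analytic chart of $H$ at $1$ whose derivative is the identity of $\fh$. For $\zeta\in\fh_0$ and $v\in\sigma^0$, let $g\in H$ have coordinate $\varpi^n\zeta$, and put
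\[
f_{\zeta,v}:=c_n^{-1}(f_v-g^{-1}f_v)\in\pi .
\]
For $\bar u\in\ov U_0$ we have $(g^{-1}f_v)(\bar u)=\sigma(m(g\bar u))^{-1}v$. By \eqref{eq:iota} and Step 2, the function $f_{\zeta,v}$ takes values in $\sigma^0$ on $\ov U_0$, and
\begin{equation}\label{eq:reduction}
f_{\zeta,v}(\bar u)\equiv\phi(P_\zeta(\bar u))v\pmod{\varpi_C}.
\end{equation}

We claim that $\|f_{\zeta,v}\|\le c_1$, with $c_1$ independent of $j$, $n$, $\zeta$ and $v$. The sets $V_i:=t^{-i}V$ increase and exhaust $X\setminus\{sB\}$. Near $sB$ we have $|f_v(t^{-1}y)|=|\omega(t)|^2|f_v(y)|$ for the norm of $\cE$. So $|f_v|=O(\theta^{bi})$ outside $V_{i-1}$. There is a constant $n_0\ge0$ such that $t^igt^{-i}\in H_0$ for $0\le i\le i_0:=\lfloor(n-n_0)/b\rfloor$. For such $i$ and $\bar u\in\ov U_0$, the element
\[
m(g\,t^{-i}\bar ut^i)=m(t^igt^{-i}\bar u)\in Z_0
\]
is at distance $O(|\varpi|_F^{n-bi})$ from $1$. Hence on $V_i\setminus V_{i-1}$ (and on $V_0$ if $i=0$) we get
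\[
|f_v-g^{-1}f_v|=O(\theta^{bi}\tilde\eta_{n-bi})=O(\tilde\eta_n).
\]
The complement of $V_{i_0}$ is $g$-stable, so on it both terms are $O(\theta^{bi_0})=O(\tilde\eta_n)$. As $\tilde\eta_n=|c_n|$, the claim follows.

\emph{Step 4: conclusion.} We may assume that $H_0$ acts isometrically on $I$. Let $\Lambda$ be the closed $\cO$-module of all $f\in\pi$ with $\|f\|\le c_1$ and $f(\ov U_0)\subset\sigma^0$. It is $H_0$-stable, and $H_0$ acts on its image in $\cC(V,\sigma^0/\varpi_C\sigma^0)$ by translation. Let $\mathcal P$ be the $\cO_F$-module of finite sums of $H_0$-translates of the $P_\zeta$ with $\zeta\in\fh_0$. By \eqref{eq:reduction} and additivity, the image of $\Lambda$ contains $(\phi\circ P')v$ for all $P'\in\mathcal P$ and $v\in\sigma^0$.

Let $V'\subset V$ be compact open. Apply Lemma~\ref{lem:dense} to $1_{V'}$ times the elements of a basis of $\fd_0$. We obtain $j$ such that for every $a\in\varpi^j\fd_0$, some $P'\in\mathcal P$ is congruent to $1_{V'}a$ modulo $\varpi^{j+1}\fd_0$. Take $\phi$ for this $j$, and take $a$ with $\phi(a)\ne0$. Then $\phi\circ P'=\phi(a)1_{V'}$, where $\phi(a)$ is a nonzero scalar. So $\Lambda$ maps onto $\cC(V,\sigma^0/\varpi_C\sigma^0)$. As $\Lambda$ is closed and bounded, it maps onto $\cC(\ov U_0,\sigma^0)$ by successive approximation.
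\end{proof}

\subsection{Proofs of Theorems~\ref{thm:B} and~\ref{thm:C}}
We return to arbitrary $G$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:A} it suffices to treat $I_\alpha(\sigma)$. If it is reducible, then $U_\alpha$ acts unipotently on a nonzero subrepresentation. This follows from Corollary~\ref{cor:rankone}(i) when $\langle\lambda,\alpha^\vee\rangle\ge0$, and from Propositions~\ref{prop:holder} and~\ref{prop:wild} otherwise. Conversely, the closure of such a subrepresentation is proper, because $U_\alpha$ has no nonzero fixed vector in the subspace $\cC_c(U_\alpha,\sigma)$ of $I_\alpha(\sigma)$.

Let $\operatorname{char}F=\operatorname{char}C=0$. Then $U_\alpha$ is an increasing union of isomorphic, topologically finitely generated open subgroups. So the continuous functions on $U_\alpha$ killed by a given power of the augmentation ideal form a finite-dimensional space. Hence any subrepresentation on which $U_\alpha$ acts unipotently is finite-dimensional. The converse follows from the proof of Lemma~\ref{lem:fd}.
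\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
In cases (b) and (c), a unipotent action of a root subgroup on a $C$-vector space is trivial. In case (b) the group is $p$-divisible, while its image has $p$-power exponent. In case (c) the group is torsion, while its image is torsion-free. So $L'$ acts trivially on $\tau$, by Lemma~\ref{lem:fd} in these cases and by Lemma~\ref{lem:mautner} in case (a). Thus $\sigma=\tau|_Z$.

Now (ii)$\Rightarrow$(iii) follows from the extension property recalled in the introduction, and (iii)$\Rightarrow$(i) is clear. Suppose that (i) holds. In case (a) we have $\lambda=0$, so (ii) follows from Theorem~\ref{thm:A} and Corollary~\ref{cor:rankone}(i). In the other cases, Theorem~\ref{thm:B} gives $\alpha\notin\Delta_L$ and a nonzero $L'_\alpha$-fixed vector in $I_\alpha(\sigma)$. Then $Z\cap L'_\alpha$ acts trivially on $\sigma$.
\end{proof}

\subsection{Split groups}
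The factorization of multiplicative polynomial maps used below is known, cf.\ \cite{DTV}. We include a proof because we also need continuity of the factors.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
By Theorem~\ref{thm:A} we may assume $\Delta=\{\alpha\}$, so that $\un H=\SL_2$. Put $\psi:=(\chi\circ\alpha^\vee)^{-1}$. If $|\psi(\varpi)|\ge1$, then $\psi^{-1}$ is non-positive algebraic only when it is trivial, and Corollary~\ref{cor:rankone}(i) applies. So assume $|\psi(\varpi)|<1$, and put $\psi(0):=0$. On $Us\cong F$ the function $f_1$ is a constant multiple of $\psi$, so $\pi$ is the closed span of the additive translates of $\psi$. If $\psi=\kappa_1\cdots\kappa_d$, this span is finite-dimensional and $I$ is reducible.

Conversely, let $I$ be reducible. By Propositions~\ref{prop:holder} and~\ref{prop:wild}, there is a largest $d\ge1$ such that the $d$-fold differences of $\psi$ do not all vanish. These differences are constants. They define a nonzero multi-additive map $\Psi\colon F^d\to C$ with
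\[
\Psi(aa_1,\dots,aa_d)=\psi(a)\Psi(a_1,\dots,a_d).
\]
Hence the elements $1\otimes a^{\otimes d}-\psi(a)$ generate a proper ideal of the ring $C\otimes_\Z F^{\otimes_\Z d}$. A maximal ideal containing it gives a field $C'\supset C$ and embeddings $\kappa_i\colon F\to C'$ with $\psi=\kappa_1\cdots\kappa_d$.

We then have $\Psi(a_1,\dots,a_d)=\sum_{\rho\in\mathfrak S_d}\prod_i\kappa_{\rho(i)}(a_i)$. Each distinct term occurs the same number of times, and this number is nonzero in $C$ because $\Psi\ne0$. Let $\mathcal W$ be the $C$-span of the functions $\Psi(\,\cdot\,,a_2,\dots,a_d)$. It is a finite-dimensional space of continuous functions, on which $F^\times$ acts continuously by dilation. By linear independence of characters, each $\kappa_i$ lies in $\mathcal W\otimes_CC'$. It is an eigenvector with eigencharacter $\kappa_i|_{F^\times}$. So $\kappa_i$ takes values in a finite extension of $C$ and is continuous.
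\end{proof}

\begin{remark}\label{rk:length}
Let $G=\SL_2(F)$ with $\operatorname{char}F=p$, and let $C\supset F$ be perfect. Let $\psi$ be the inclusion of $F$ in $C$. The principal series consists of the continuous functions on $F^2\setminus\{0\}$ that are homogeneous of degree $1$. For each $n$, the forms of degree $p^n$ in $x^{1/p^n}$ and $y^{1/p^n}$ give a subrepresentation of dimension $p^n+1$, and these subrepresentations increase with $n$. So the finite length property proved in \cite{AH1} fails in our generality, even though the irreducibility criterion persists.
\end{remark}

\begin{thebibliography}{AHHV}

\bibitem[AHHV]{AHHV} N. Abe, G. Henniart, F. Herzig, and M.-F. Vign\'eras, \emph{A classification of irreducible admissible mod $p$ representations of $p$-adic reductive groups}, J. Amer. Math. Soc. \textbf{30} (2017), 495--559.

\bibitem[AH1]{AH1} N. Abe and F. Herzig, \emph{On the irreducibility of $p$-adic Banach principal series of $p$-adic reductive groups}, arXiv:2303.13287.

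\bibitem[AH2]{AH2} N. Abe and F. Herzig, \emph{On the irreducibility of $p$-adic Banach principal series of $p$-adic $\GL_3$}, arXiv:2303.13289.

\bibitem[BH]{BH} D. Ban and J. Hundley, \emph{On reducibility of $p$-adic principal series representations of $p$-adic groups}, Represent. Theory \textbf{20} (2016).

\bibitem[Bor]{Bor} A. Borel, \emph{Linear algebraic groups}, second ed., Graduate Texts in Mathematics 126, Springer, 1991.

\bibitem[DTV]{DTV} A. Djament, A. Touz\'e, and C. Vespa, \emph{D\'ecompositions \`a la Steinberg sur une cat\'egorie additive}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023).

\bibitem[GT]{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. \textbf{171} (2010), 1753--1850.

\bibitem[Kap]{Kap} I. Kaplansky, \emph{The Weierstrass theorem in fields with valuations}, Proc. Amer. Math. Soc. \textbf{1} (1950), 356--357.

\bibitem[Lin]{Lin} G. Linden, \emph{The functors $\mathcal F^G_P$ over local fields of positive characteristic}, arXiv:2407.06873.

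\bibitem[Mih]{Mih} T. Mihara, \emph{Schneider--Teitelbaum duality over a non-spherically complete field}, arXiv:2606.18999.

\bibitem[Sch]{Sch} P. Schneider, \emph{Continuous representation theory of $p$-adic Lie groups}, International Congress of Mathematicians, Vol. II, Eur. Math. Soc., 2006.

\bibitem[ST]{ST} P. Schneider and J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. \textbf{153} (2003), 145--196.

\bibitem[Vig]{Vig} M.-F. Vign\'eras, \emph{S\'erie principale modulo $p$ de groupes r\'eductifs $p$-adiques}, Geom. Funct. Anal. \textbf{17} (2008).

\end{thebibliography}

\end{document}
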